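\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\g{\mathfrak{g}}
\def\F{\mathcal{F}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\I{\mathcal{I}}
\def\X{\mathcal{X}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\a{\alpha}
\def\ab{\underline{\alpha}}
\def\ep{\epsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\Lb{\underline{L}}
\def\pa{\partial}
\def\les{\lesssim}
\newcommand{\D}{\mbox{$D \mkern-13mu /$\,}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{On generic scattering in the energy space for the Maxwell-Klein-Gordon and Yang-Mills-Higgs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Yang-Mills-Higgs equations on $\R^{3+1}$, which include the Maxwell-Klein-Gordon equations, for data that are only assumed to have finite energy. We show that every solution has a radiation field, and that this field depends continuously on the solution in the weak topology. We then prove asymptotic completeness on a dense $G_\delta$ subset of the energy space. For such data all the energy is radiated, and after an explicit gauge transformation the solution converges to a free wave in the energy norm. The solution is also stable in this norm, uniformly in time. The gauge group is any compact Lie group, and no smallness, symmetry, neutrality or spatial decay rate is assumed.
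\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of finite energy gauge fields on Minkowski space, with metric $\mathrm{diag}(-1,1,1,1)$. Let $G$ be a compact Lie group, realized as a group of matrices, whose Lie algebra $\g$ carries an invariant inner product. Let $G$ act orthogonally on a finite dimensional Euclidean space $V$. A $\g$-valued $1$-form $A$ defines the covariant derivative and the curvature
\[
D_\mu=\pa_\mu+A_\mu,\qquad F_{\mu\nu}=\pa_\mu A_\nu-\pa_\nu A_\mu+[A_\mu,A_\nu],
\]
where $A_\mu$ acts on $V$ by the representation and on $\g$ by the bracket. Define $J:V\times V\to\g$ by
\[
\langle J(\phi,\chi),\xi\rangle=\langle \xi\phi,\chi\rangle,\qquad \xi\in\g .
\]
For a constant $\la\geq0$, the Yang-Mills-Higgs equations for $A$ and a $V$-valued field $\phi$ are
\begin{equation}
\label{YMH}\tag{YMH}
\begin{cases}
D^\mu F_{\mu\nu}=J(\phi,D_\nu\phi);\\
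D^\mu D_\mu\phi=\la|\phi|^2\phi.
\end{cases}
\end{equation}
The choice $G=U(1)$, $V=\mathbb{C}$, $\la=0$ gives the Maxwell-Klein-Gordon (MKG) equations. The choice $V=0$ gives the Yang-Mills equations, and the trivial group gives the defocusing cubic wave equation.

\bigskip

We pose the Cauchy problem in the temporal gauge $A_0=0$. The data are the values of $(A,\phi,E,\pi)$ at $t=0$, where $E_i=F_{0i}=\pa_tA_i$ and $\pi=\pa_t\phi$. They are \textsl{admissible} if
\begin{equation}
\label{gauss}
D^iE_i+J(\phi,\pi)=0.
\end{equation}
We collect the gauge covariant quantities in a single field $\F$ and write the conserved energy as
\[
\F=\Big((F_{\mu\nu})_{\mu<\nu},\ (D_\mu\phi)_\mu,\ \sqrt{\la/2}\,|\phi|\phi\Big),\qquad \E=\frac12\int_{\R^3}|\F|^2dx,
\]
where $|\F|$ is the Euclidean norm. The only nonlinear existence result that we use is that of Eardley-Moncrief \cite{EM1}, \cite{EM2}.

\begin{thm}
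\label{thm:EM}
Smooth, compactly supported, admissible data generate a smooth solution of \eqref{YMH} on $\R^{3+1}$ in the temporal gauge. Two smooth solutions in this gauge whose data agree on a ball agree on its domain of dependence.
\end{thm}

Such data and solutions will be called \textsl{regular}. Klainerman-Machedon extended global existence to data of finite energy, for MKG in \cite{KM1} and for Yang-Mills in \cite{KM2}; see also Oh \cite{Oh}. Their construction does not describe the solutions at large times.

\bigskip

The existing asymptotic theory rests on spatial decay of the data. Rapidly decaying fields can be treated by conformal compactification \cite{Chr}, \cite{CBC}, \cite{Tau}. For charged solutions of MKG, Lindblad-Sterbenz \cite{LS} treated small data. Yang \cite{Yang} proved decay of the energy flux for large data whose chargeless part has finite energy with the weight $(1+|x|)^{\kappa}$, $\kappa>1$. Pointwise decay for large data was then obtained by Yang-Yu \cite{YY} and Wei-Yang-Yu \cite{WYY}. The last paper allows any $\kappa>1$ and includes non-abelian fields without charge. Solutions of MKG with prescribed radiation fields in weighted spaces were constructed in \cite{DMWY}.

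The exponent $\kappa=1$ is scale invariant. Below it the distant part of the data can be strongly nonlinear at every large scale, so that the exterior region is no longer a small data problem. In the energy space itself one knows that the local energy decays, by Glassey-Strauss \cite{GS}. This does not say whether the solution becomes linear. Even for the defocusing wave equation with an energy subcritical power, scattering of all finite energy solutions is recorded as an open conjecture by Shen \cite{Shen2}, who proves partial results in \cite{Shen1}, \cite{Shen2}.

\bigskip

The question of what finite energy solutions do at large times is raised at the beginning of \cite{Yang}. We show that all of them have radiation fields and that generic ones scatter.

\bigskip

We first fix the space of data. For $0\leq\kappa<1$, let $\X_\kappa$ be the set of admissible data with
\[
A,\phi\in H^1_{loc},\qquad \phi\in L^6,\qquad (1+|x|)^{\kappa/2}\F\in L^2 .
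\]
Convergence in $\X_\kappa$ means convergence of $(A,\phi)$ in $H^1_{loc}$ and of $(1+|x|)^{\kappa/2}\F$ in $L^2$. This is a complete metric space; the condition $\phi\in L^6$ passes to limits by \eqref{hardy} below. The energy space is $\X_0$.

We write $S=(A,\phi)$ for a solution. We say that $S_n\to S$ if the data converge in $\X_0$ and $\F_n\to\F$ in $C([-T,T];L^2)$ for every $T$. Then $(A_n,\phi_n)$ converges in $C([-T,T];L^2_{loc})$, by integration in time. A \textsl{finite energy solution} is a limit, in this sense, of regular solutions. It solves \eqref{YMH} in the sense of distributions and conserves $\E$. This class is closed under limits and contains every smooth solution with data in $\X_0$ (see Section \ref{sec:dense}). It therefore contains the solutions of \cite{KM1}, \cite{KM2}, \cite{Oh}, written in the temporal gauge.

Next we define the radiation profile. In polar coordinates $x=r\om$ put
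\[
u=t-r,\qquad L=\pa_t+\pa_r,\qquad \Lb=\pa_t-\pa_r,
\]
and let $e_1,e_2$ be an orthonormal frame tangent to the spheres. Let $U(t,x)\in G$ be the parallel transport along outgoing light rays, starting from the unit cylinder:
\begin{equation}
\label{defU}
LU+A_rU=0\quad\text{for } r\geq1,\qquad U=1\quad\text{for } r\leq1.
\end{equation}
For a finite energy solution this ODE is solvable on almost every ray. The field $U^{-1}\F$, with $U^{-1}$ acting on each component, is $\F$ expressed in the outgoing radial gauge. Set
\[
P(t)(u,\om)=\frac r2\,U^{-1}\big(D_{\Lb}\phi,\ F(\Lb,e_1),\ F(\Lb,e_2)\big)(t,r\om),\qquad r=t-u>0,
\]
and $P(t)=0$ for $u\geq t$. We regard $P(t)$ as an element of
\[
\cH=L^2\big(\R\times\Sp;\ V\oplus(\g\otimes T^*\Sp),\ du\,d\om\big).
\]
Finally, a \textsl{free field} is $\F^{0}=(F^0,\pa\phi^0,0)\in C(\R;L^2)$, where the $\g$-valued form $F^0$ solves the linear Maxwell equations without source and the $V$-valued function $\phi^0$ solves the linear wave equation. Our main theorem is the following.

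\begin{thm}
\label{thm:main}
Let $G$, $V$ and $\la\geq0$ be as above.
\begin{itemize}
\item[1.] Existence of the radiation field. For every finite energy solution, $P(t)$ converges weakly in $\cH$ as $t\to\infty$. The limit $\G$ satisfies $\|\G\|^2\leq\E$. If $S_n\to S$, then $\G_n\to\G$ weakly in $\cH$.

\item[2.] Scattering and stability. For a finite energy solution $S$ the following are equivalent:
\begin{itemize}
\item[(a)] $\|\G\|^2=\E$;
\item[(b)] there is a free field $\F^0$ with $\lim_{t\to\infty}\|U^{-1}\F(t)-\F^0(t)\|_{L^2(\R^3)}=0$;
\item[(c)] whenever finite energy solutions $S_n$ converge to $S$,
\[
\lim_{n\to\infty}\ \sup_{t\geq0}\|U_n^{-1}\F_n(t)-U^{-1}\F(t)\|_{L^2(\R^3)}=0.
\]
\end{itemize}

\item[3.] Generic asymptotic completeness. There is a set $\cO\subset\X_0$, containing all regular data, such that $\cO\cap\X_\kappa$ is a dense $G_\delta$ subset of $\X_\kappa$ for every $0\leq\kappa<1$, with the following properties. Each data set in $\cO$ generates exactly one finite energy solution $S$. This solution and its time reflection satisfy (a), (b) and (c). Moreover $S_n\to S$ for any finite energy solutions $S_n$ whose data converge in $\X_0$ to those of $S$.
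\end{itemize}
\end{thm}

Some comments on the statement are in order.

\begin{remark}
A time independent gauge transformation multiplies $\G$ by a $G$-valued function of $\om$. Hence $|\G|$ and the property (a) are gauge invariant. When (a) holds, the proof gives
\[
\lim_{t\to\infty}\frac12\int_{r<t-\tau}|\F(t)|^2dx=\int_\tau^\infty\int_{\Sp}|\G|^2d\om\,du .
\]
The left side is the energy flux through the forward light cone with vertex $(\tau,0)$. This flux therefore tends to zero as $\tau\to\infty$, which is the finite energy counterpart of the flux decay in \cite{Yang}.
\end{remark}

\begin{remark}
The data in \cite{LS}, \cite{Yang}, \cite{YY}, \cite{WYY} all lie in $\X_{1/2}$, which is meagre in $\X_0$. Indeed, the sublevel sets of the weighted energy are closed. They have no interior, since one can add a small and distant regular piece to any regular data. Coulomb tails of size $r^{-2}$ belong to every $\X_\kappa$, so charges, abelian or not, need no separate treatment here. The set $\cO$ is also residual among the smooth data in $\X_\kappa$, when $C^\infty_{loc}$ convergence is added to the topology.
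\end{remark}

\begin{remark}
By part 3, every regular solution is stable for all time under perturbations that are small only in the energy space. Such a perturbation can be infinitely large in the scale invariant weighted norm and can carry any charge.
\end{remark}

\begin{remark}
For the trivial group we have $U=1$. The theorem then says that the solution of $\pa_t^2\phi-\Delta\phi+\phi^3=0$ scatters in $\dot H^1\times L^2$ for generic data in $(\dot H^1\cap L^4)\times L^2$.
\end{remark}

\begin{remark}
We do not prove that every finite energy solution scatters, and we obtain no rate of convergence in (b). For data outside $\cO$, the assertions of the theorem are parts 1 and 2.
\end{remark}

The main step is to control the solution near null infinity by the energy alone. Let $\psi=r\phi$ and let $\D$ be the covariant derivative on the unit sphere. The outgoing part of the scalar field obeys
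\[
D_LD_{\Lb}\psi=r^{-2}\D^B\D_B\psi+\cdots .
\]
For localized data the right side is $O(r^{-2})$, and one integrates along light rays. For finite energy data the incoming radiation can make both $\psi$ and the angular part of the connection grow almost like $r^{1/2}$. The nonlinear terms are then at the borderline of integrability.

We pair the equation with a test function $\chi$ that is parallel along the rays, and move one derivative onto $\chi$. The growth of $\D\chi$ and of $\psi$ is driven by the incoming components of the field. Hardy's inequality on the light cone bounds the resulting integral by a product of two energy fluxes, with no logarithmic loss. One of these is the flux of the incoming components, and at late times it is controlled by the tail of the initial energy. The pairing therefore converges, and it does so uniformly on compact sets of data.

It follows that the unradiated energy $\E-\|\G\|^2$ is upper semicontinuous. It vanishes for regular solutions, by the conformal method. It remains to show that regular data are dense, although general data carry charges. We do this by pulling the data back under a map of $\R^3$ that folds a distant shell onto the central ball with reversed orientation. This preserves \eqref{gauss} exactly and cancels all the charges at a small cost in energy.

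\bigskip

Several tools are taken from earlier work. Testing against a dense class is Cook's method \cite{Cook}. Tsutsumi-Yajima \cite{TY} first obtain a weak scattering state and then improve the convergence with the help of a conservation law. The control of a connection by its curvature in a radial gauge is used in \cite{EM2}. Our estimate for the incoming flux is a variant of the method of Dafermos-Rodnianski \cite{DR}, as applied in \cite{Yang}, and of the inward energy of \cite{Shen1}. The relative energy method is due to C. Dafermos \cite{Daf}; see \cite{Struwe} for wave equations. A different extension procedure for Yang-Mills data is given in \cite{OT}.

\bigskip

Section \ref{sec:prelim} contains the equations in a null frame and the energy estimates. In Section \ref{sec:null} we construct the radiation field. In Section \ref{sec:regular} we show that regular solutions scatter and are dense. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:final}.

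\section{Preliminaries and energy estimates}
\label{sec:prelim}

We write $B_R$ for the ball of radius $R$ centered at the origin. Unless stated otherwise, implicit constants depend only on $G$, $V$ and $\la$. Since $|\pa_i|\phi||\leq|D_i\phi|$, the Sobolev, trace and Hardy inequalities give, for $\phi\in L^6$ and $s\geq0$,
\begin{equation}
\label{hardy}
\|\phi\|_{L^6}\les\|D_x\phi\|_{L^2},\qquad s\int_{\Sp}|\phi(s\om)|^2d\om+\int_{r>s}\frac{|\phi|^2}{r^2}dx\les\int_{r>s}|D_x\phi|^2dx .
\end{equation}

The components of $\F$ that do not appear in $P$ are
\[
\F^\flat=\Big(\tfrac1{\sqrt2}D_L\phi,\ \tfrac1{\sqrt2}F(L,e_B),\ F(\pa_t,\pa_r),\ F(e_1,e_2),\ D_{e_B}\phi,\ \sqrt{\la/2}\,|\phi|\phi\Big),\qquad B=1,2.
\]
The decomposition is pointwise orthogonal, and
\begin{equation}
\label{split}
\E=\frac12\|U^{-1}\F(t)\|_{L^2}^2=\|P(t)\|_{\cH}^2+\frac12\|U^{-1}\F^\flat(t)\|_{L^2}^2 .
\end{equation}
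The second equality also holds for the difference of two fields. For a free field we define $P^0$ and $\F^{0\flat}$ in the same way, with $U=1$. We recall the following fact from linear scattering theory \cite{Fr}, \cite{LP}: for every free field, $P^0(t)$ converges strongly in $\cH$ and $\|\F^{0\flat}(t)\|_{L^2}\to0$ as $t\to\infty$, and every element of $\cH$ arises as such a limit.

The transport $U$ depends continuously on the solution. Indeed, \eqref{defU} gives $L(U^{-1}U_n)=U^{-1}(A-A_n)_rU_n$, so that
\[
|U_n-U|(t,r\om)\les\int_1^r|A_n-A|(t-r+s,s\om)\,ds,\qquad r\geq1 .
\]
Thus $S_n\to S$ implies $U_n(t)\to U(t)$ in $L^2_{loc}$, uniformly for bounded $t$. The matrices $U_n$ are bounded, and $\{\F(t):|t|\leq T\}$ is compact in $L^2$. Hence
\begin{equation}
\label{contU}
S_n\to S\quad\Longrightarrow\quad \sup_{|t|\leq T}\|U_n^{-1}\F_n(t)-U^{-1}\F(t)\|_{L^2}\to0\quad\text{for all } T .
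\end{equation}
In particular $P_n(t)\to P(t)$ in $\cH$ for each $t$.

\subsection{The equations in the null frame}

Consider a regular solution. The indices $B,C$ now refer to coordinates on the unit sphere. They are raised, and norms are taken, with the metric of the unit sphere. The derivative $\D$ combines $A$ with the Levi-Civita connection of $\Sp$. Put
\[
\psi=r\phi,\qquad \a_B=F(L,\pa_B),\qquad \ab_B=F(\Lb,\pa_B),\qquad q=r^2F(\pa_t,\pa_r),\qquad \si_{BC}=F(\pa_B,\pa_C),
\]
with $|\si|^2=\frac12\langle\si_{BC},\si^{BC}\rangle$. In polar coordinates \eqref{YMH} reads
\begin{align*}
r^2(D_t^2-D_r^2)\psi&=\D^B\D_B\psi-\la|\psi|^2\psi,\\
r^2(D_tF_{tB}-D_rF_{rB})&=\D^C\si_{CB}-J(\psi,\D_B\psi),\\
D_rq+\D^BF_{tB}&=-J(\psi,D_t\psi),\\
D_tq+\D^BF_{rB}&=-J(\psi,D_r\psi).
\end{align*}
The Bianchi identity gives $r^2(D_tF_{rB}-D_rF_{tB})=-\D_Bq$, and we have $r^2[D_t,D_r]=q$. So the outgoing components satisfy
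\begin{equation}
\label{eqout}
\begin{split}
r^2D_LD_{\Lb}\psi&=\D^B\D_B\psi-q\psi-\la|\psi|^2\psi,\\
r^2D_L\ab_B&=\D^C\si_{CB}+\D_Bq-J(\psi,\D_B\psi),
\end{split}
\end{equation}
and the incoming components satisfy
\begin{equation}
\label{eqin}
\begin{split}
r^2D_{\Lb}D_L\psi&=\D^B\D_B\psi+q\psi-\la|\psi|^2\psi,\\
r^2D_{\Lb}\a_B&=\D^C\si_{CB}-\D_Bq-J(\psi,\D_B\psi).
\end{split}
\end{equation}
We also have
\begin{equation}
\label{eqL}
D_Lq=-\D^B\a_B-J(\psi,D_L\psi),\qquad D_L\si_{BC}=\D_B\a_C-\D_C\a_B,\qquad [D_L,\D_B]=\a_B .
\end{equation}
We abbreviate
\[
Y=(D_{\Lb}\psi,\ab),\qquad \mathfrak a=|D_L\psi|^2+|\a|^2,\qquad \mathfrak c=r^{-2}\Big(|\D\psi|^2+|q|^2+|\si|^2+\frac\la2|\psi|^4\Big),
\]
and let $a(t,r)$, $c(t,r)$ be the integrals of $\mathfrak a$, $\mathfrak c$ over $\Sp$. Since $D_{\Lb}\psi=rD_{\Lb}\phi-\phi$ and $|D_r\psi|^2=r^2|D_r\phi|^2+\pa_r(r|\phi|^2)$, we have
\begin{equation}
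\label{PY}
2UP=Y+(\phi,0),\qquad 4\E=\int_0^\infty\int_{\Sp}|Y|^2d\om\,dr+\int_0^\infty(a+2c)\,dr .
\end{equation}

\subsection{The flux estimates using the multipliers $\pa_t$ and $wL$}

For $T>0$ define
\[
w_T(s)=\min\{1,(s/T)^{1/2}\},\qquad \I(T)=\int_{\R^3}w_T(|x|)\,|\F(0,x)|^2dx .
\]
By dominated convergence, $\I(T)\to0$ as $T\to\infty$ for all data in $\X_0$. Let $C_u$ denote the cone $\{t-r=u,\ t\geq0\}$.

\begin{lem}
\label{lem:flux}
For every regular solution, every $u\in\R$ and every $T>0$,
\[
\int_{C_u}c\,dt\leq2\E,\qquad \int_{C_u}w_T(t)\,a\,dt+\int_0^\infty(a+c)(T,r)\,dr\les\I(T).
\]
\end{lem}

\begin{proof}
The energy flux through $C_u$ is $\frac12\int_{C_u}(r^2|D_L\phi|^2+|\a|^2+\mathfrak c)\,d\om\,dt$, and it is at most $\E$. This is the first bound.

For the second, pair \eqref{eqin} with $(D_L\psi,\a)$, integrate by parts on $\Sp$ and use \eqref{eqL}. The commutator term $\langle\a_B\psi,\D^B\psi\rangle$ cancels against $-\langle\a^B,J(\psi,\D_B\psi)\rangle$. The term $\langle q\psi,D_L\psi\rangle$ cancels against $-\langle q,J(\psi,D_L\psi)\rangle$. What remains is
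\[
r^2\Lb a+L(r^2c)=0 .
\]
Let $w=w_T(t+r)$. Then $\Lb w=0$. For $t\geq0$, concavity of $w_T$ gives $Lw\leq2w/(t+r)\leq2w/r$. Hence
\[
\pa_t\big(w(a+c)\big)+\pa_r\big(w(c-a)\big)=\Big(Lw-\frac{2w}r\Big)c\leq0 .
\]
Integrate this over $\{t\geq0,\ t-r\leq u\}$ and over $\{0\leq t\leq T\}$. On the axis $c=0$, so the boundary term there has a favorable sign. Both $2\int_{C_u}wa\,dt$ and $\int_0^\infty w(a+c)(T,r)\,dr$ are therefore bounded by
\[
\int_0^\infty w_T(r)(a+c)(0,r)\,dr\les\int_{\R^3}w_T(r)\big(|\F|^2+r^{-2}|\phi|^2\big)(0,x)\,dx\les\I(T).
\]
The last step follows by integrating the Hardy inequality in \eqref{hardy} against $w_T'(s)\,ds$. Finally, $w\geq w_T(t)$ everywhere, and $w=1$ on $\{t=T\}$.
\end{proof}

\subsection{The relative energy estimate}

On bounded time intervals, regular solutions are stable under rough perturbations.

\begin{lem}
\label{lem:rel}
Let $\hat S$ be a regular solution with data supported in $B_R$, and let $T>0$. There is a constant $C=C(\hat S,T)$ such that every finite energy solution $S$ satisfies
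\[
\sup_{|t|\leq T}\|\F(t)-\hat\F(t)\|_{L^2}\leq C\|\F(0)-\hat\F(0)\|_{L^2}+C\|(A-\hat A,\phi-\hat\phi)(0)\|_{L^2(B_{R+T})}.
\]
\end{lem}

\begin{proof}
The inequality passes to limits, so we may assume that $S$ is regular. Write $\delta A=A-\hat A$, and similarly for the other fields. Let $D$ be the covariant derivative of $S$, and put $d_j=D_j\phi-\hat D_j\hat\phi$ and $\cV(\phi)=\frac\la4|\phi|^4$. Subtracting the equations in the temporal gauge gives
\begin{align*}
\pa_t\delta E_j&=D^i\delta F_{ij}-J(\phi,d_j)+\mathcal R,& \pa_t\delta F_{ij}&=D_i\delta E_j-D_j\delta E_i+\mathcal R,\\
\pa_t\delta\pi&=D^jd_j-\cV'(\phi)+\cV'(\hat\phi)+\mathcal R,& \pa_td_j&=D_j\delta\pi+\delta E_j\,\phi+\mathcal R .
\end{align*}
Here $\mathcal R$ denotes terms bounded by a constant times $|\hat\F|(|\delta A|+|\delta\phi|)$. Set
\[
Q=\cV(\phi)-\cV(\hat\phi)-\langle\cV'(\hat\phi),\delta\phi\rangle=\frac\la2|\hat\phi|^2|\delta\phi|^2+\la\Big(\langle\hat\phi,\delta\phi\rangle+\frac12|\delta\phi|^2\Big)^2 .
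\]
This is comparable to $\la(|\hat\phi|+|\delta\phi|)^2|\delta\phi|^2$, and hence to $\la\big||\phi|\phi-|\hat\phi|\hat\phi\big|^2$. Moreover
\[
\pa_tQ-\langle\cV'(\phi)-\cV'(\hat\phi),\delta\pi\rangle=\langle\cV'(\phi)-\cV'(\hat\phi)-\cV''(\hat\phi)\delta\phi,\hat\pi\rangle=O\big(|\hat\pi||\delta\phi|\,Q^{1/2}\big).
\]
The relative energy
\[
y(t)=\int_{\R^3}\frac12\Big(|\delta E|^2+\sum_{i<j}|\delta F_{ij}|^2+|\delta\pi|^2+|d|^2\Big)+Q\,dx
\]
is thus comparable to $\|\F(t)-\hat\F(t)\|_{L^2}^2$. When we differentiate it, the terms containing $D$ cancel after integration by parts. The terms $\langle\delta E^j\phi,d_j\rangle$ and $-\langle\delta E^j,J(\phi,d_j)\rangle$ cancel by the definition of $J$.

For $|t|\leq T$ the field $\hat\F$ is bounded and supported in $B_{R+T}$. Let $z(t)=\|(\delta A,\delta\phi)(t)\|_{L^2(B_{R+T})}^2$. Since $\pa_t(\delta A,\delta\phi)=(\delta E,\delta\pi)$, we obtain
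\[
|y'|+|z'|\leq C\,y^{1/2}z^{1/2}.
\]
The lemma follows from Gronwall's inequality.
\end{proof}

\section{Estimates near null infinity}
\label{sec:null}

In this section we regard $U(t)$ as the function $(u,\om)\mapsto U(t,(t-u)\om)$. The next proposition is the key estimate of the paper.

\begin{prop}
\label{prop:key}
Let $T_0,k\geq1$, $K=[-k,T_0-1]$ and $T_1=2(T_0+k)$. Let $\chi_0\in\cH$ be smooth and supported in $K\times\Sp$. For a finite energy solution put $\eta=U(T_0)^{-1}\chi_0$. Then
\begin{equation}
\label{key}
|\langle P(t)-P(t'),\eta\rangle_{\cH}|\leq C\big(T^{-1/2}+\I(T)^{1/2}\big)\qquad\text{for all } t,t'\geq T\geq T_1 .
\end{equation}
The constant $C$ depends only on $\chi_0$, $T_0$, $k$ and on upper bounds for $\E$ and $\|A(0)\|_{L^2(B_{T_1})}$.
\end{prop}

\begin{proof}
If $S_n\to S$, then $P_n(t)\to P(t)$, $\eta_n\to\eta$ and $\I_n(T)\to\I(T)$. We may therefore assume that the solution is regular. In this proof the implicit constants have the same dependence as $C$.

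We work in the coordinates $(t,u,\om)$ on the region $t\geq T_0$, $u\in K$. There $r\geq1$, and $L$ is differentiation in $t$ at fixed $(u,\om)$. For $t\geq T_1$ we also have $r\geq t/2$. Let $\chi(t)=U(t)\eta$, so that
\[
D_L\chi=0,\qquad \chi(T_0)=\chi_0,\qquad |\chi|=|\chi_0|\les1 .
\]
Define
\[
\Lambda(t)=\int_K\int_{\Sp}\langle Y,\chi\rangle\,d\om\,du .
\]
By \eqref{PY} and the trace inequality in \eqref{hardy},
\begin{equation}
\label{LamP}
|2\langle P(t),\eta\rangle_{\cH}-\Lambda(t)|\les\|\phi(t)\|_{L^2(K\times\Sp)}\les t^{-1/2},\qquad t\geq T_1 .
\end{equation}
So it suffices to bound $\int_T^\infty|\Lambda'|\,dt$.

We have $\Lambda'=\iint\langle D_LY,\chi\rangle\,d\om\,du$. Insert \eqref{eqout} and integrate by parts once on $\Sp$. This gives
\begin{align*}
|\Lambda'|&\les\int_K\int_{\Sp}r^{-2}\Big[\big(|\D\psi|+|q|+|\si|\big)|\D\chi|+\big(|\D\psi|+|q|+\la|\psi|^2\big)|\psi|\Big]d\om\,du\\
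&\les\int_K\int_{\Sp}\mathfrak c^{1/2}\,\frac Zr\,d\om\,du,\qquad\text{where } Z=|\D\chi|+|\psi| .
\end{align*}
By the Cauchy-Schwarz inequality and the first bound of Lemma \ref{lem:flux},
\begin{equation}
\label{CS}
\int_T^\infty|\Lambda'|\,dt\les\Big(\int_K\int_{\Sp}\int_T^\infty\frac{Z^2}{t^2}\,dt\,d\om\,du\Big)^{1/2}.
\end{equation}

The commutator formula in \eqref{eqL} shows that $D_L\D_B\chi=\a_B\chi$. Hence on each ray
\begin{equation}
\label{Zray}
Z(t)\les Z(T_0)+\int_{T_0}^t\mathfrak a^{1/2}ds .
\end{equation}
The initial term is bounded in $L^2(K\times\Sp)$. For $\psi$ this follows from \eqref{hardy}. For $\D\chi_0$ it follows from
\[
\|A(T_0)\|_{L^2(B_{T_1})}\leq\|A(0)\|_{L^2(B_{T_1})}+T_0\sqrt{2\E}.
\]
For the integral term we use the following inequality, valid for $f\geq0$:
\begin{equation}
\label{whardy}
\int_T^\infty\frac1{t^2}\Big(\int_0^tf\,ds\Big)^2dt\leq\frac2T\Big(\int_0^Tf\,ds\Big)^2+8\int_T^\infty f^2ds\leq8\int_0^\infty w_Tf^2ds .
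\end{equation}
The first step is Hardy's inequality on $[T,\infty)$. The second is the Cauchy-Schwarz inequality together with $\int_0^Tw_T^{-1}ds=2T$.

Apply \eqref{whardy} on each ray, with $f=\mathfrak a^{1/2}$ for $s\geq T_0$ and $f=0$ for $s<T_0$. By \eqref{Zray} and the second bound of Lemma \ref{lem:flux},
\[
\int_K\int_{\Sp}\int_T^\infty\frac{Z^2}{t^2}\,dt\,d\om\,du\les\frac1T+\int_K\int_{C_u}w_T(t)\,a\,dt\,du\les\frac1T+\I(T).
\]
Together with \eqref{LamP} and \eqref{CS}, this proves \eqref{key}.
\end{proof}

We can now construct the radiation field. Multiplication by $U(T_0)^{-1}$ is unitary on $L^2(K\times\Sp)$, and $T_0$, $k$ are arbitrary. Hence the functions $\eta$ of Proposition \ref{prop:key} are dense in $\cH$. By \eqref{split}, $\|P(t)\|^2\leq\E$. Since $\I(T)\to0$, the estimate \eqref{key} shows that $P(t)$ converges weakly to some $\G$, and $\|\G\|^2\leq\E$. From now on we write $P(\infty)=\G$. Then \eqref{key} also holds when $t$ or $t'$ is infinite.

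The dependence of the constant in \eqref{key} allows us to exchange the limits in $n$ and in $t$.

\begin{prop}
\label{prop:weak}
Suppose that $S_n\to S$, and let $t_n\in(0,\infty]$ tend to infinity. Then $P_n(t_n)\to\G$ weakly in $\cH$.
\end{prop}

\begin{proof}
The sequence $P_n(t_n)$ is bounded, so it suffices to test against $\eta=U(T_0)^{-1}\chi_0$. Let $\eta_n=U_n(T_0)^{-1}\chi_0$, which converges to $\eta$ in $\cH$. For fixed $T\geq T_1$ write
\begin{align*}
\langle P_n(t_n)-\G,\eta\rangle={}&\langle P_n(t_n),\eta-\eta_n\rangle+\big(\langle P_n(T),\eta_n\rangle-\langle P(T),\eta\rangle\big)\\
&+\langle P_n(t_n)-P_n(T),\eta_n\rangle+\langle P(T)-\G,\eta\rangle .
\end{align*}
The first line tends to zero as $n\to\infty$, by \eqref{contU}. The data converge in $\X_0$, so the constant in \eqref{key} is independent of $n$, and $\I_n(T)\to\I(T)$. Thus
\[
\limsup_{n\to\infty}|\langle P_n(t_n)-\G,\eta\rangle|\leq2C\big(T^{-1/2}+\I(T)^{1/2}\big).
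\]
Now let $T\to\infty$.
\end{proof}

Taking $t_n=\infty$ completes the proof of part 1 of Theorem \ref{thm:main}. The norm is weakly lower semicontinuous and $\E_n\to\E$, so we also obtain
\begin{equation}
\label{usc}
S_n\to S\quad\Longrightarrow\quad\limsup_{n\to\infty}\big(\E_n-\|\G_n\|^2\big)\leq\E-\|\G\|^2 .
\end{equation}

\section{Solutions with compactly supported data}
\label{sec:regular}

\subsection{The energy identity at null infinity}

The following lemma is an application of the classical conformal method \cite{Chr}, \cite{CBC}, \cite{Tau}. We include the proof because we need the exact identity.

\begin{lem}
\label{lem:conf}
Every regular solution satisfies $\|\G\|^2=\E$.
\end{lem}

\begin{proof}
Let the data be supported in $B_R$ and put $s=t+R+1$. For $t\geq0$ the solution vanishes where $s-r\leq1$. The inversion
\[
(\tilde t,\tilde x)=\frac{(-s,x)}{s^2-r^2}
\]
maps $\{s>r\}$ conformally onto $\{\tilde t<-|\tilde x|\}$. By the conformal invariance of \eqref{YMH}, the transported connection $\tilde A$ and the field $\tilde\phi=(s^2-r^2)\phi$ solve the same equations.

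The disc $\{\tilde t=-1,\ |\tilde x|<1\}$ is the image of the hyperboloid $s^2-r^2=s$, on which $s-r\leq1$. The solution vanishes on the part of this hyperboloid with $t\geq0$, and the remaining part is bounded. So the induced data on the disc are smooth and compactly supported. Extend them by zero and apply Theorem \ref{thm:EM}. On the cone $\{-1\leq\tilde t<-|\tilde x|\}$ the resulting global solution agrees with $(\tilde A,\tilde\phi)$, once the latter is put in the temporal gauge. This cone is bounded, so $\tilde F$, $\tilde\phi$ and all their covariant derivatives are bounded on it. Its preimage contains $\{s-r\geq1\}$.

The inversion fixes $\om$, and
\[
\tilde t-\tilde r=-\frac1{s-r},\qquad \tilde t+\tilde r=-\frac1{s+r}.
\]
It follows that $\tilde\psi=\psi$, $\tilde q=q$, $\tilde\si=\si$ and $Y=(s-r)^{-2}\tilde Y$. Thus for $t\geq0$ the quantities $\psi$, $q$, $\si$ and their angular covariant derivatives are bounded. By \eqref{eqout}, with a constant depending on the solution,
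\[
|Y|\leq C(u+R+1)^{-2}\,\mathbf 1_{\{u\geq-R\}},\qquad |D_LY|\leq Cr^{-2}.
\]
The second bound shows that $U^{-1}Y$ converges along every outgoing ray. By the first bound and dominated convergence, $U^{-1}Y(t)$, extended by zero for $u\geq t$, converges in $\cH$. The limit is $2\G$, by the first identity in \eqref{PY} and because $|\phi|\leq C/r$. Finally, $\int_0^\infty(a+c)(t,r)\,dr\to0$ by Lemma \ref{lem:flux}. The second identity in \eqref{PY} now gives $4\E=\|2\G\|^2$.
\end{proof}

\subsection{Density of regular data}
\label{sec:dense}

\begin{lem}
\label{lem:dense}
Regular data are dense in $\X_\kappa$ for every $0\leq\kappa<1$. If the given data are smooth, the approximations can be chosen to agree with them on any prescribed ball.
\end{lem}

\begin{proof}
Implicit constants may depend on $\kappa$. Fix data in $\X_\kappa$ and $\ep>0$. By \eqref{hardy}, for all large $R_0$,
\begin{equation}
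\label{tail}
\int_{r>R_0}r^\kappa|\F|^2dx+\int_{R_0<r<2R_0}r^{\kappa-2}|\phi|^2dx<\ep .
\end{equation}

\textsl{Step 1: smoothing on the ball $B=B_{2R_0}$.} This step is omitted for smooth data. Choose $(A_n,\phi_n,E_n',\pi_n)$, smooth on the closed ball, such that $(A_n,\phi_n)\to(A,\phi)$ in $H^1(B)$ and $(E_n',\pi_n)\to(E,\pi)$ in $L^2(B)$. Let $D_n$ be the covariant derivative of $A_n$. By \eqref{gauss} and the embeddings $H^1\subset L^6$ and $L^{3/2}(B)\subset H^{-1}(B)$,
\[
g_n:=D_n^iE_{n,i}'+J(\phi_n,\pi_n)\to0\quad\text{in } H^{-1}(B).
\]
For $f\in H^1_0(B;\g)$ we have $\|f\|_{L^6}\les\|D_nf\|_{L^2}$, as in \eqref{hardy}. Since $A_n$ is bounded in $L^3(B)$, it follows that $\|f\|_{H^1}\leq C\|D_nf\|_{L^2}$ with $C$ independent of $n$. Hence the Dirichlet problem $D_n^iD_{n,i}f_n=-g_n$ has a solution with $\|D_nf_n\|_{L^2}\to0$, and this solution is smooth in $B$.

The data $(A_n,\phi_n,E_n'+D_nf_n,\pi_n)$ are smooth and admissible on $B$, and $\F_n\to\F$ in $L^2(B)$. We replace the original data on $B$ by these, with $n$ large, and drop the index. By \eqref{tail} there is $R\in(R_0,2R_0)$ such that
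\begin{equation}
\label{sphere}
R^{3+\kappa}\int_{\Sp}\big(|\F|+R^{-1}|\phi|\big)^2(R\om)\,d\om\les\ep .
\end{equation}

\textsl{Step 2: folding.} Let $0<\delta<2R_0-R$ and $N>4R$. Choose a smooth function $h\geq0$ on $[0,\infty)$ such that
\begin{itemize}
\item $h(r)=r$ on $[0,R]$, and $0\leq h'\leq1$ on $[R,R+\delta]$;
\item $h$ is constant on $[R+\delta,N]$;
\item $h$ decreases to zero on $[N,2N]$ with $|h'|\les R/N$, and $h=0$ on $[2N,\infty)$.
\end{itemize}
Choose also a smooth function $m$ which equals $1$ on $[0,2R]$, is comparable to $R/r$ on $[2R,2N]$, vanishes on $[3N,\infty)$, and satisfies $|m|+r|m'|\les R/r$ for $r\geq R$.

The map $\Theta(r\om)=h(r)\om$ is smooth from $\R^3$ to $B$. Let $*$ be the Hodge star of $\R^3$. Define new data by
\[
A^\sharp=\Theta^*A,\qquad *E^\sharp=\Theta^*(*E),\qquad \phi^\sharp=m\,\phi\circ\Theta,\qquad \pi^\sharp dx=m^{-1}\Theta^*(\pi\,dx),
\]
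where $\pi^\sharp=0$ for $r\geq2N$. These data are smooth, are supported in $\overline{B_{3N}}$, and are unchanged on $B_R$. The constraint \eqref{gauss} is the identity of $3$-forms
\[
d_A(*E)+J(\phi,\pi)\,dx=0 .
\]
It is preserved by pullback, and the two factors of $m$ cancel in $J$. So the new data are regular.

It remains to estimate their energy outside $B_R$. The differential of $\Theta$ multiplies radial vectors by $h'$ and tangential vectors by $h/r$. With the old data evaluated at $\Theta(x)$, this gives
\begin{gather*}
|E^\sharp|+|F^\sharp_{ij}|\les\Big(\frac{h^2}{r^2}+\frac{h|h'|}r\Big)|\F|,\qquad |\pi^\sharp|\leq\frac{|h'|h^2}{mr^2}|\pi|,\\
|D^\sharp_x\phi^\sharp|\les|m'||\phi|+|m|\Big(|h'|+\frac hr\Big)|D_x\phi|,\qquad |\phi^\sharp|^2=m^2|\phi|^2 .
\end{gather*}
We estimate $\int r^\kappa|\F^\sharp|^2dx$ in three regions.

On $R\leq r\leq R+\delta$ the field $\F^\sharp$ is bounded independently of $\delta$ and $N$. The contribution is $O(\delta)$.

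On $R+\delta\leq r\leq N$ we have $h'=0$, so
\[
|\F^\sharp(r\om)|\les\frac{R^2}{r^2}\big(|\F|+R^{-1}|\phi|\big)\big(h(R+\delta)\,\om\big).
\]
Since $\kappa<1$, we have $R^4\int_R^\infty r^{\kappa-2}dr\les R^{3+\kappa}$. By \eqref{sphere} and continuity, the contribution is $\les\ep$ when $\delta$ is small.

On $N\leq r\leq3N$ we have $|\F^\sharp|\leq CN^{-2}$ with $C$ independent of $N$. The contribution is $O(N^{\kappa-1})$.

Taking $\delta$ small and $N$ large, we obtain $\int_{r>R}r^\kappa|\F^\sharp|^2dx\les\ep$. On $B_R$ the new data are as close as we wish to the original ones, and outside $B_R$ the original ones satisfy \eqref{tail}. Since $\ep$ is arbitrarily small and $R_0$ is arbitrarily large, the lemma follows.
\end{proof}

In particular, a smooth solution $S$ with data in $\X_0$ is a finite energy solution in our sense. To see this, take regular data that converge to those of $S$ and agree with them on $B_n$. The corresponding solutions equal $S$ for $r\leq n-|t|$. At time $t$, the energy of either solution outside this region is at most its initial energy outside $B_{n-2|t|}$. This tends to zero, uniformly for bounded $t$.

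\section{Scattering and stability in the energy space}
\label{sec:final}

We first prove part 2 of Theorem \ref{thm:main}. By \eqref{split} and the weak convergence of $P(t)$, the identity (a) holds if and only if
\begin{equation}
\label{strong}
\|P(t)-\G\|_{\cH}+\|\F^\flat(t)\|_{L^2}\to0\quad\text{as } t\to\infty .
\end{equation}
Assume \eqref{strong}, and let $\F^0$ be the free field with $P^0(t)\to\G$. Applying \eqref{split} to the difference $U^{-1}\F-\F^0$ gives (b). Conversely, (b) implies that $P(t)$ converges strongly and that $\F^\flat(t)\to0$, because free fields have these properties. This is \eqref{strong}. So (a) and (b) are equivalent.

Next assume (a), and suppose that (c) fails. Then there are solutions $S_n\to S$ and times $t_n\geq0$ with
\begin{equation}
\label{contra}
\inf_n\|U_n^{-1}\F_n(t_n)-U^{-1}\F(t_n)\|_{L^2}>0 .
\end{equation}
By \eqref{contU}, $t_n\to\infty$. Proposition \ref{prop:weak} shows that $P_n(t_n)\to\G$ weakly. On the other hand,
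\[
\|P_n(t_n)\|^2+\frac12\|\F_n^\flat(t_n)\|_{L^2}^2=\E_n\to\E=\|\G\|^2 .
\]
Hence $P_n(t_n)\to\G$ strongly and $\F^\flat_n(t_n)\to0$ in $L^2$. Together with \eqref{strong}, this contradicts \eqref{contra}.

Finally assume (c), and take regular solutions $S_n\to S$. Then
\[
\|\G_n-\G\|\leq\sup_{t\geq0}\|P_n(t)-P(t)\|\to0 .
\]
By Lemma \ref{lem:conf}, $\|\G\|^2=\lim\|\G_n\|^2=\lim\E_n=\E$. This completes the proof of part 2.

\bigskip

We turn to part 3. For a finite energy solution $S$, let $\ell(S)$ be the sum of the values of $\E-\|\G\|^2$ for $S$ and for its time reflection $(A,\phi)(-t,x)$. For $j\geq1$, let $\cO_j$ be the set of data in $\X_0$ that have an open neighborhood $\mathcal N$ with the following two properties:
\begin{itemize}
\item[(i)] any two finite energy solutions with data in $\mathcal N$ satisfy $\sup_{|t|\leq j}\|\F(t)-\F'(t)\|_{L^2}\leq1/j$;
\item[(ii)] any finite energy solution with data in $\mathcal N$ satisfies $\ell(S)\leq1/j$.
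\end{itemize}
The set $\cO_j$ is open by definition.

We claim that it contains the data of every regular solution $\hat S$. Property (i) holds in a small neighborhood of these data, by Lemma \ref{lem:rel}. If (ii) held in no neighborhood, there would be solutions $S_n$ with $\ell(S_n)>1/j$ whose data converge to those of $\hat S$. Lemma \ref{lem:rel} gives $S_n\to\hat S$. Then \eqref{usc} and Lemma \ref{lem:conf}, applied in both time directions, give $\ell(S_n)\to0$. This contradiction proves the claim.

The inclusion $\X_\kappa\subset\X_0$ is continuous. By Lemma \ref{lem:dense}, $\cO_j\cap\X_\kappa$ is therefore open and dense in $\X_\kappa$. Put $\cO=\bigcap_j\cO_j$. By Baire's theorem, $\cO\cap\X_\kappa$ is a dense $G_\delta$ subset of $\X_\kappa$. The same argument applies in the space of smooth data, by the second assertion of Lemma \ref{lem:dense}.

Now take data in $\cO$ and approximate them by regular data. By (i), the corresponding fields form a Cauchy sequence in $C([-T,T];L^2)$ for every $T$. So the given data generate a finite energy solution $S$. Property (i) also shows that $S_n\to S$ whenever the data of $S_n$ converge to those of $S$. In particular $S$ is unique. By (ii), $\ell(S)=0$. Thus $S$ and its time reflection satisfy (a), and hence (b) and (c) by part 2. This proves Theorem \ref{thm:main}. \qed

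\begin{thebibliography}{99}

\bibitem{CBC}
Y.~Choquet-Bruhat and D.~Christodoulou.
Existence of global solutions of the Yang-Mills, Higgs and spinor field equations in $3+1$ dimensions.
{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 14(4):481--506, 1981.

\bibitem{Chr}
D.~Christodoulou.
Solutions globales des \'equations de champ de Yang et Mills.
{\em C. R. Acad. Sci. Paris S\'er. I Math.}, 293:139--141, 1981.

\bibitem{Cook}
J.~M. Cook.
Convergence to the M{\o}ller wave-matrix.
{\em J. Math. and Phys.}, 36:82--87, 1957.

\bibitem{Daf}
C.~M. Dafermos.
The second law of thermodynamics and stability.
{\em Arch. Rational Mech. Anal.}, 70:167--179, 1979.

\bibitem{DR}
M.~Dafermos and I.~Rodnianski.
A new physical-space approach to decay for the wave equation with applications to black hole spacetimes.
In {\em XVIth International Congress on Mathematical Physics}, pages 421--432. World Sci. Publ., 2010.

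\bibitem{DMWY}
W.~Dai, H.~Mei, D.~Wei, and S.~Yang.
The Maxwell-Klein-Gordon equation with scattering data.
arXiv:2302.08732.

\bibitem{EM1}
D.~Eardley and V.~Moncrief.
The global existence of Yang-Mills-Higgs fields in $4$-dimensional Minkowski space. I.
{\em Comm. Math. Phys.}, 83(2):171--191, 1982.

\bibitem{EM2}
D.~Eardley and V.~Moncrief.
The global existence of Yang-Mills-Higgs fields in $4$-dimensional Minkowski space. II.
{\em Comm. Math. Phys.}, 83(2):193--212, 1982.

\bibitem{Fr}
F.~G. Friedlander.
Radiation fields and hyperbolic scattering theory.
{\em Math. Proc. Cambridge Philos. Soc.}, 88:483--515, 1980.

\bibitem{GS}
R.~T. Glassey and W.~A. Strauss.
Decay of classical Yang-Mills fields.
{\em Comm. Math. Phys.}, 65:1--13, 1979.

\bibitem{KM1}
S.~Klainerman and M.~Machedon.
On the Maxwell-Klein-Gordon equation with finite energy.
{\em Duke Math. J.}, 74(1):19--44, 1994.

\bibitem{KM2}
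S.~Klainerman and M.~Machedon.
Finite energy solutions of the Yang-Mills equations in $\R^{3+1}$.
{\em Ann. of Math. (2)}, 142(1):39--119, 1995.

\bibitem{LP}
P.~D. Lax and R.~S. Phillips.
{\em Scattering Theory}.
Academic Press, 1967.

\bibitem{LS}
H.~Lindblad and J.~Sterbenz.
Global stability for charged-scalar fields on Minkowski space.
{\em IMRP Int. Math. Res. Pap.}, Art. ID 52976, 2006.

\bibitem{Oh}
S.-J. Oh.
Finite energy global well-posedness of the Yang-Mills equations on $\R^{1+3}$: an approach using the Yang-Mills heat flow.
{\em Duke Math. J.}, 164(9):1669--1732, 2015.

\bibitem{OT}
S.-J. Oh and D.~Tataru.
The hyperbolic Yang-Mills equation for connections in an arbitrary topological class.
{\em Comm. Math. Phys.}, 365:685--739, 2019.

\bibitem{Shen1}
R.~Shen.
Inward/outward energy theory of non-radial solutions to 3D semi-linear wave equation.
arXiv:1910.09805.

\bibitem{Shen2}
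R.~Shen.
Exterior scattering of non-radial solutions to energy subcritical wave equations.
arXiv:2009.13991.

\bibitem{Struwe}
M.~Struwe.
On uniqueness and stability for supercritical nonlinear wave and Schr\"odinger equations.
{\em Int. Math. Res. Not.}, 2006.

\bibitem{Tau}
G.~Taujanskas.
Large data decay of Yang-Mills-Higgs fields on Minkowski and de Sitter spacetimes.
arXiv:1902.08519.

\bibitem{TY}
Y.~Tsutsumi and K.~Yajima.
The asymptotic behavior of nonlinear Schr\"odinger equations.
{\em Bull. Amer. Math. Soc. (N.S.)}, 11:186--188, 1984.

\bibitem{WYY}
D.~Wei, S.~Yang, and P.~Yu.
On the global dynamics of Yang-Mills-Higgs equations.
arXiv:2203.12143.

\bibitem{Yang}
S.~Yang.
On global behavior of solutions of the Maxwell-Klein-Gordon equations.
arXiv:1511.00250.

\bibitem{YY}
S.~Yang and P.~Yu.
On global dynamics of the Maxwell-Klein-Gordon equations.
arXiv:1804.00078.

\end{thebibliography}

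\end{document}
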